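\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{thm*}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{assumption}[lemma]{Assumption}
\newtheorem{construction}[lemma]{Construction}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\diag}{diag}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}

\title[Serre's Conjecture II in type $E_7$]{Fundamental subgroups, conics and\\ Serre's Conjecture II in type $E_7$}
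\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Serre's Conjecture II for all groups of type $E_7$, including those whose Tits algebra has index $8$. Along the way we show that, in characteristic $0$ and cohomological dimension at most $3$, the Rost invariant has trivial kernel for every group of type $E_7$ with a Heisenberg parabolic subgroup.
\end{abstract}

\maketitle

\section{Introduction}

Serre's Conjecture II \cite{Ser62} predicts that $H^1(k,G)$ is trivial for every simply connected semisimple group $G$ over a perfect field $k$ of cohomological dimension at most $2$. Merkurjev and Suslin proved it for inner type $A$, see \cite{Sus85}. Bayer-Fluckiger and Parimala \cite{BP95} proved it for the other classical groups and for types $G_2$ and $F_4$. For type $E_7$, Gille \cite{Gil01} proved it when the Tits algebra of $G$ has index at most $4$; see also Chernousov \cite{Che03} and the monograph \cite{Gil19}. However, the index can be $8$, in which case $G$ is anisotropic. As far as we know, this case has remained open. We remove the restriction on the index.

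\begin{thm*}[A]
Let $k$ be a perfect field with $\cd_2(k)\le 2$ and $\cd_3(k)\le 2$, and let $G$ be a simply connected $k$-group of type $E_7$. Then $H^1(k,G)=1$. Moreover, $G$ is determined up to isomorphism by its Tits algebra.
\begin{proof}
See Theorem \ref{thm: main}.
\end{proof}
\end{thm*}

The proof has three parts. We show that $G$ contains a form $\SL_1(Q)$ of a root $\SL_2$, so that $G$ becomes isotropic over the function field of the conic $C$ of $Q$. We show that every $G$-torsor over $k$ becomes trivial over $k(C)$. Finally, we descend from $k(C)$ to $k$. The field $k(C)$ has cohomological dimension $3$ in general, so the second part needs the following result.

\begin{thm*}[B]
Let $G$ be a simply connected group of type $E_7$ over a field $F$ of characteristic $0$. The Rost invariant of $G$ has trivial kernel on $H^1(F,G)$ if
\begin{itemize}
\item $G$ contains a split root $\SL_2$ and $\cd_2(F)\le 3$, or
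\item $G$ contains two commuting split root $\SL_2$'s and $\cd_2(F)\le 4$.
\end{itemize}
\begin{proof}
See Theorem \ref{thm: rost}.
\end{proof}
\end{thm*}

The first item includes the Tits index $E_{7,1}^{66}$, and the second covers all groups of relative rank at least $2$. We do not address the open cases of the conjecture in types $D_4$, $E_6$ and $E_8$.

\subsection*{Fundamental subgroups}
We call a form of a root $\SL_2$ a fundamental subgroup. A split one gives the Lie algebra a $5$-grading whose outer components have dimension $1$, as for the Lie algebra of a structurable algebra of skew dimension one. Smet \cite{Sme25} studies these Lie algebras through hermitian cubic norm structures. After a quadratic \'etale extension the grading refines to a $G_2$-grading, with an $\mathfrak{sl}_3$ on the long roots; one computes there and then descends.

We likewise pass to quadratic extensions and descend. When a split fundamental subgroup exists, we place any other fundamental subgroup in a descended form of this $\SL_3$. Its centralizer then moves our questions into groups of type $D_6$ whose algebra has index at most $2$. The underlying geometry is known. Three generic extremal elements generate $\mathfrak{sl}_3$ \cite{CSUW01}, and the resulting decompositions of involutions of degree $12$ are those of \cite{GQ09,QT15}. The same geometry appears in the solution by \v{C}esnavi\v{c}ius \cite{Ces26} of the Kneser--Tits problem in dimension $2$.

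\subsection*{Torsors over conics}
Our descent tool is Proposition \ref{prop: chain}. It says that a torsor which dies over $F(C)$ is reached from the trivial torsor by finitely many twists, each inside a single fundamental subgroup. The proof uses Hecke modifications of $G$-torsors on $C$ at points of degree $2$. It relies on Harder's strong approximation argument \cite{Har67} and on Grothendieck's classification of torsors on the projective line \cite{Gro57}. For quadratic and hermitian forms, descent along conics was studied in \cite{Ros90,Dej01,PSS01}.

\subsection*{The Rost invariant}
For the split group of type $E_7$, the kernel of the Rost invariant is trivial by work of Garibaldi \cite{Gar01} and Chernousov \cite{Che03}. We obtain Theorem (B) from this case by descending along three conics in succession. For groups with trivial Tits algebra, the relation between the Rost invariant and isotropy was studied by motivic methods in \cite{GPS16} and, up to extensions of odd degree, in \cite{GHZ26}. For Theorem (A) we need Tits algebras of index $4$, and we cannot allow extensions of odd degree.

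\subsection*{Outline}
Section \ref{sec: fund} describes fundamental subgroups and the subgroups of type $A_2$ that contain them. Section \ref{sec: conic} treats torsors over conics. Section \ref{sec: rost} combines the two to prove Theorem (B). Section \ref{sec: two} proves Theorem (A) in characteristic $0$, and a short appendix deduces the case of positive characteristic.

\subsection*{Notation}
Fields have characteristic $0$, except in Theorem \ref{thm: main} and the appendix. Throughout, $G$ is a simply connected group of type $E_7$ with Lie algebra $\g$ and center $Z=\{1,z_G\}$. We write $t(G)$ for the Brauer class of its Tits algebra, which belongs to the $56$-dimensional representation $V$. This class has exponent dividing $2$ and index dividing $8$. Brauer groups are written additively, $n_Q$ is the norm form of a quaternion algebra $Q$, and $\Hy$ is the hyperbolic plane.

For $\xi\in H^1(F,H)$ we write $H_\xi$ for the twisted group. We identify $H^1(F,H_\xi)$ with $H^1(F,H)$ by the bijection sending $1$ to $\xi$. A class \textit{comes from} a subgroup $H'$ if it lies in the image of $H^1(F,H')$. For $z\in H(F)$ of order $2$ and $c\in F^\times$, the image of $(c)\in H^1(F,\{1,z\})$ is denoted by $(c)_z$. We refer to \cite{KMRT} for algebras with involution and Galois cohomology.

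\section{Fundamental subgroups}\label{sec: fund}

\subsection{Fundamental subgroups and Tits algebras}

Here we fix terminology and collect standard facts about the subgroups of type $A_1D_6$.

\begin{definition}
A line in $\g\otimes\bar F$ is \textit{extremal} if it is a root space for some maximal torus. Its stabilizer is a parabolic subgroup with Levi factor of type $D_6$. Hence any two extremal lines are root spaces $\g_\alpha,\g_\beta$ for a common maximal torus. They are \textit{opposite} if $\beta=-\alpha$, which is an open condition.

An $F$-subgroup $S$ of $G$ is \textit{fundamental} if, over $\bar F$, it is the $\SL_2$ generated by two opposite root groups. Then $S\cong\SL_1(Q)$ for a quaternion algebra $Q$, and we write $Q(S)$ for the Brauer class of $Q$. We write $z_S$ for the central involution of $S$.
\end{definition}

\begin{construction}\label{con: perp}
Let $S$ be fundamental and let $S^\perp$ be its connected centralizer. This is a simply connected group of type $D_6$. Over $\bar F$, let $N$ be the standard representation of $S$, let $W$ be the $12$-dimensional representation of $S^\perp$, and let $\Delta,\Delta'$ be the half-spin representations, labeled so that
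\begin{equation}\label{eq: branching}
V=(N\otimes W)\oplus\Delta',\qquad \g=\Lie S\oplus\Lie S^\perp\oplus(N\otimes\Delta).
\end{equation}
Thus $S^\perp=\Spin(\A,\sigma)$ for an algebra $\A$ of degree $12$ with an orthogonal involution of trivial discriminant. Tits algebras are additive on tensor products, so
\begin{equation}\label{eq: tits}
[\A]=t(G)+Q(S),
\end{equation}
and the components of the Clifford algebra have classes $Q(S)$ and $t(G)$. Let $z_W$ generate the kernel of $S^\perp\to\SO(W)$. Comparing actions on the faithful representation $V$ shows that
\begin{equation}\label{eq: center}
z_S=z_Gz_W,
\end{equation}
and that $z_S$ is also a central element of $S^\perp$, acting as $-1$ on $W$.

We call a subspace of $W$ \textit{rational} if it corresponds to a right ideal of $\A$. A fundamental subgroup $S'\subset S^\perp$ acts nontrivially on a nondegenerate rational subspace $U$ of dimension $4$, its \textit{support}, and fixes $U^\perp$. We have $\Spin(U)=S'\times S''$ for another fundamental subgroup $S''$, the \textit{partner} of $S'$. This product contains $z_W$. Since $U$ is the tensor product of the standard representations of $S'$ and $S''$, we have
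\begin{equation}\label{eq: partner}
Q(S')+Q(S'')=[\A].
\end{equation}
Fundamental subgroups of $S^\perp$ with orthogonal supports commute.
\end{construction}

\begin{lemma}\label{lem: split}
\begin{enumerate}
\item The group $G$ has a split fundamental subgroup if and only if some extremal line is defined over $F$. In that case the variety of extremal lines is rational, and $G(F)$ is transitive on pairs of opposite extremal lines defined over $F$. In particular, all split fundamental subgroups are conjugate under $G(F)$.
\item Let $S_0\subset G$ be split and fundamental. If $G_\xi$ has a split fundamental subgroup, then $\xi$ comes from $S_0^\perp$.
\end{enumerate}
\begin{proof}
The first part follows from the big cell and the conjugacy of pairs of opposite parabolic subgroups \cite{BoT65}. In the second part, $\xi$ comes from the stabilizer of an extremal line of $\Lie S_0$, and hence from its Levi factor $M\supset S_0^\perp$. Since $M/S_0^\perp\cong\mathbb{G}_m$, it comes from $S_0^\perp$.
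\end{proof}
\end{lemma}

\subsection{Subgroups of type $A_2$}

We now construct the long root subgroup of a $G_2$-grading over the base field, and find fundamental subgroups in its centralizer.

\begin{lemma}\label{lem: Y}
Suppose that $G$ has a split fundamental subgroup, and let $S$ be any fundamental subgroup. Then $S$ lies in an $F$-subgroup $Y$ which contains a split fundamental subgroup and which is, over $\bar F$, the $\SL_3$ of a root subsystem of type $A_2$.
\begin{proof}
We first work over $\bar F$. Let $\pm\theta$ be the roots of $S$, let $\g=\bigoplus_{i=-2}^2\g_i$ be the grading defined by $\theta^\vee$, and let $M$ be the Levi subgroup with Lie algebra $\g_0$. It normalizes $S$. Choose a root $\beta$ of $\g_1$ and put $\beta'=\theta-\beta$. The roots $\pm\beta,\pm\beta',\pm\theta$ define a subgroup $Y_0\cong\SL_3$ containing $S$.

The $M$-orbit of $v=e_\beta+e_{\beta'}$ is open in $\g_1$. Indeed, the Cartan subalgebra shows that $e_\beta,e_{\beta'}\in[\g_0,v]$. Any other root $\gamma$ of $\g_1$ pairs to $1$ with one of $\beta,\beta'$, say $\beta$, and to $0$ with the other. Then $[e_{\gamma-\beta},v]$ is a nonzero multiple of $e_\gamma$. Hence $[\g_0,v]=\g_1$.

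The lines $\exp(\g_1\oplus\g_2)\cdot\g_{-\theta}$ form an open set of extremal lines. It follows that $MY_0\cdot\g_{-\theta}$ is dense in the variety of extremal lines.

As an $S$-module, $\Lie Y_0$ is the sum of $\Lie S$, two standard representations, and the line spanned by $\diag(1,1,-2)$. A general line $x\in Y_0\cdot\g_{-\theta}$ has nonzero components in the last three summands. The subalgebra generated by $x$ and $\Lie S$ then contains $\diag(1,1,-2)$, which separates the two standard representations. So this subalgebra is $\Lie Y_0$. Therefore, for $x$ in a dense open set of extremal lines, $x$ and $\Lie S$ generate an $M$-conjugate of $\Lie Y_0$.

By Lemma \ref{lem: split} we can take such an $x$ defined over $F$. The subalgebra it generates with $\Lie S$ is the Lie algebra of an $F$-subgroup $Y\supset S$. The stabilizer of $x$ in $Y$ is a Borel subgroup. So $Y$ is quasi-split, and its highest root gives a split fundamental subgroup.
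\end{proof}
\end{lemma}

\begin{construction}\label{con: j}
Let $Y$ be as in Lemma \ref{lem: Y}, let $S_0\subset Y$ be split and fundamental, and apply Construction \ref{con: perp} to $S_0$. Here $[\A]=t(G)$. The centralizer of $S_0$ in $Y$ is a torus of dimension $1$. Let $j\in\Lie S_0^\perp\subset\A$ span its Lie algebra.

Over $\bar F$ the connected centralizer of $Y$ is $\SL_6$, and
\[ V=(\mathbf{3}\otimes\mathbf{6})\oplus(\mathbf{3}^*\otimes\mathbf{6}^*)\oplus\textstyle\bigwedge^3\mathbf{6}. \]
Hence $W=W^+\oplus W^-$, where $j$ acts by opposite nonzero scalars on the totally isotropic subspaces $W^\pm$ of dimension $6$. The centralizer of $j$ in $\mathfrak{so}(W)$ is $\mathfrak{gl}(W^+)$. Its derived algebra contains the centralizer $\mathfrak{sl}_6$ of $Y$, and so equals it. Consequently, a fundamental subgroup of $S_0^\perp$ that commutes with $j$ commutes with $Y$.
\end{construction}

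\begin{lemma}\label{lem: star}
Let $S_0\subset Y$ be as in Construction \ref{con: j}.
\begin{enumerate}
\item If $S_0^\perp$ has a split fundamental subgroup, then $Y$ commutes with a fundamental subgroup $S^*$ such that $Q(S^*)=t(G)$.
\item Let $W_1\subset W$ be a nondegenerate rational subspace of dimension $4$. There are $g\in S_0^\perp(F)$ and a fundamental subgroup $S^*$ commuting with $Y$, such that the support of $S^*$ is orthogonal to $gW_1$ and $t(G)+Q(S^*)$ has index at most $2$.
\end{enumerate}
\begin{proof}
Suppose that $U\subset W$ is nondegenerate, rational, $j$-stable and of dimension $4$. The semisimple element $j|_U$ has two opposite eigenvalues of multiplicity $2$. So it lies in one of the two factors of $\mathfrak{so}(U)\cong\mathfrak{sl}_2\oplus\mathfrak{sl}_2$, and both factors are defined over $F$. Write $\Spin(U)=S^*\times S^{**}$ with $j|_U\in\Lie S^{**}$. Then $S^*$ commutes with $j$, hence with $Y$. By (\ref{eq: partner}) we have
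\[ t(G)+Q(S^*)=Q(S^{**}). \]

It remains to choose $U$. Let $e_i$ and $f_i$ be dual bases of $W^+$ and $W^-$. We use that $S_0^\perp(F)$ is Zariski dense in $S_0^\perp$.

For (2), consider the nondegenerate subspaces $X$ of dimension $4$ for which $X+jX$ is nondegenerate of dimension $8$. They form an open set, which contains the span of $e_1+f_1,\dots,e_4+f_4$. All nondegenerate subspaces of dimension $4$ are conjugate over $\bar F$, so some $X=gW_1$ lies in this set. Take $U=(X+jX)^\perp$.

For (1), the hypothesis gives a rational totally isotropic plane. Consider the totally isotropic planes $X$ for which $U=X+jX$ is nondegenerate of dimension $4$. They form an open set, which contains the span of $e_1+f_2$ and $e_2-f_1$. As before, we can choose such an $X$ rational. Write $U=N^*\otimes N^{**}$ for the standard representations of $S^*$ and $S^{**}$. The totally isotropic planes of $U$ are the $\ell\otimes N^{**}$ and the $N^*\otimes\ell$ for lines $\ell$. The former are $j$-stable, so $X=N^*\otimes\ell$. Its stabilizer in $S^{**}$ is a Borel subgroup defined over $F$. Thus $Q(S^{**})=0$.
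\end{proof}
\end{lemma}

\section{Torsors over conics}\label{sec: conic}

This section describes the classes in $H^1(F,G)$ that die over the function field of the conic of a fundamental subgroup. No condition on the cohomological dimension is needed.

\begin{assumption}\label{ass: conic}
In this section $G$ has a fundamental subgroup $S_1\cong\SL_1(Q)$, where $Q$ is a division algebra. We write $C$ for the conic of $Q$ and put $K=F(C)$.
\end{assumption}

\subsection{Elementary modifications}

For a closed point $v$ of $C$, let $O_v=F(v)[[\pi]]$ be the completed local ring and let $K_v$ be its fraction field. The field $F(v)$ splits $Q$, so we can identify $S_1$ with $\SL_2$ over $F(v)$. Put
\[ \theta^\vee(t)=\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix},\qquad u(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad D_v=G(O_v)\,\theta^\vee(\pi)\,G(O_v). \]
Let $x^+$ and $x^-$ be the extremal lines of strictly upper and strictly lower triangular matrices. For $g\in G(F(v))$ and $a\in F(v)$, put $\delta(g,a)=g\,u(a\pi)\,\theta^\vee(\pi)$.

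\begin{lemma}\label{lem: local}
\begin{enumerate}
\item The group $G(K_v)$ is generated by $G(O_v)$ and $\theta^\vee(\pi)$.
\item Every coset in $D_v/G(O_v)$ contains some $\delta(g,a)$. If $g'\in G(F(v))$ and $g'x^-=gx^-$, then the same coset contains some $\delta(g',a')$, with $a'=0$ if $a=0$.
\item If $a\neq0$, this coset contains $\exp(X/\pi)$ for some $X\in gx^-$ defined over $F(v)$.
\end{enumerate}
\begin{proof}
(1) By the Cartan decomposition \cite{BrT72}, $G(K_v)$ is generated by $G(O_v)$ and the $\lambda(\pi)$, where $\lambda$ runs over the cocharacter lattice $\Lambda$ of a maximal split torus of $G_{F(v)}$. This lattice is the orthogonal complement, in the coroot lattice, of the roots of the anisotropic kernel. The first node of the Tits index is circled, so by \cite{Tit66} the kernel has type $D_6$, $D_4A_1$, $D_4$, $(3A_1)''$ or is trivial. Accordingly, $\Lambda$ contains with finite index a root lattice of type $A_1$, $2A_1$, $3A_1$, $D_4$ or $E_7$. None of these has a proper even overlattice. So $\Lambda$ is generated by coroots defined over $F(v)$. By Lemma \ref{lem: split}, they are all conjugate to $\theta^\vee$ under $G(F(v))$.

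(2) Let $\Gamma$ be the stabilizer of the coset $\theta^\vee(\pi)G(O_v)$ in $G(O_v)$, and let $G_1$ be the kernel of $G(O_v)\to G(F(v))$. In the grading by $\theta^\vee$, the group $\Gamma$ contains $\exp(\pi O_v\g_1\oplus\pi^2O_v\g_2)$. It also contains the $O_v$-points of the stabilizer of $x^-$. The big cell therefore gives $G_1=u(\pi F(v))\,(G_1\cap\Gamma)$. So for fixed $g$, the cosets $\delta(g,a)G(O_v)$ form the $G_1$-orbit of $\delta(g,0)G(O_v)$. This last coset depends only on $gx^-$. Both claims follow, as $G(O_v)=G(F(v))G_1$.

(3) This follows from
\[ u(a\pi)\,\theta^\vee(\pi)=\begin{pmatrix}1&0\\(a\pi)^{-1}&1\end{pmatrix}\begin{pmatrix}\pi&a\\-a^{-1}&0\end{pmatrix}.\qedhere \]
\end{proof}
\end{lemma}

The lemma holds, with the same proof, at the points of $C_{\bar F}$.

\begin{definition}
Let $\E$ be a $G$-torsor on $C$ with a section $e$ over $O_v$, and let $\gamma\in G(K_v)$. The \textit{modification} of $\E$ by $\gamma$ is the torsor that agrees with $\E$ outside $v$ and has $e\gamma$ as a section over $O_v$. It depends only on the coset $\gamma G(O_v)$. We call it \textit{elementary} if $v$ has degree $2$ and $\gamma\in D_v$. This condition does not depend on $e$. It is symmetric in the two torsors, since $D_v=D_v^{-1}$.

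A torsor on $C$ is \textit{constant} if it is the pullback $\xi_C$ of a torsor $\xi$ over $F$. Every morphism from $C$ to an affine variety is constant, so $\xi_C$ determines $\xi$.
\end{definition}

We will use the theorem of Nisnevich \cite{Nis84,Guo22}: a torsor under a semisimple group scheme over a complete discrete valuation ring is trivial if it is trivial over the fraction field.

\begin{lemma}\label{lem: approx}
Let $P\in C$ be a point of degree $2$, and suppose that $\xi\in H^1(F,G)$ is trivial over $K$. Then $\xi_C$ is obtained from the trivial torsor by finitely many elementary modifications at $P$.
\begin{proof}
By the theorem of Nisnevich, $\xi_C$ is trivial over each $O_v$. So it is obtained from the trivial torsor by modifications at finitely many points, that is, by an adele of $G$. Let $\mathbb{A}$ be the ring of adeles outside $P$. We claim that
\[ G(\mathbb{A})=G(K)\prod_{v\neq P}G(O_v). \]

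Let $U^\pm$ be the unipotent radicals of the stabilizers of two opposite extremal lines in $\Lie S_1\otimes K$. The groups $U^\pm(K_v)$ generate a normal subgroup $G(K_v)^+$ of $G(K_v)$ \cite[6.2]{BoT73}, and this subgroup contains $S_1(K_v)$. By Lemma \ref{lem: local}(1), $G(K_v)=G(K_v)^+G(O_v)$. Since $C\setminus\{P\}$ is affine, $K$ is dense in $\mathbb{A}$, and so $U^\pm(K)$ is dense in $U^\pm(\mathbb{A})$. Thus the closure of $G(K)$ in $G(\mathbb{A})$ contains each $G(K_v)^+$. The claim follows because $\prod G(O_v)$ is open.

Hence $\xi_C$ is the modification of the trivial torsor by one element of $G(K_P)$. By Lemma \ref{lem: local}(1), this element is a product of elements of $D_P$.
\end{proof}
\end{lemma}

\subsection{Chains of constant torsors}

The intermediate torsors in Lemma \ref{lem: approx} need not be constant. We first repair this, and then determine what one elementary modification does to a constant torsor.

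For a torsor $\E$ on $C$, put $h(\E)=\dim H^1(C,\ad\E)$.

\begin{lemma}\label{lem: h}
\begin{enumerate}
\item A torsor $\E$ on $C$ under a simply connected simple $F$-group is constant if and only if $h(\E)=0$.
\item Let $\E$ be a $G$-torsor on $C_{\bar F}$ and let $v\in C(\bar F)$. Some modification $\E'$ of $\E$ by an element of $D_v$ satisfies $h(\E')\le\max(0,h(\E)-1)$.
\end{enumerate}
\begin{proof}
By \cite{Gro57}, a torsor on $C_{\bar F}\cong\mathbb{P}^1$ is induced from $\mathcal{O}(1)$ by a cocharacter $\lambda$ of a maximal torus. Here $\lambda$ lies in the coroot lattice, and
\[ h(\E)=\phi(\lambda)=\sum_{\beta\text{ a root}}\max(0,\langle\lambda,\beta\rangle-1). \]

(1) No minuscule coweight lies in the coroot lattice, so $h(\E)=0$ if and only if $\E_{\bar F}$ is trivial. In that case the global sections of $\E_{\bar F}$, with their Galois action, form a torsor over $F$ whose pullback is $\E$. The converse is clear.

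(2) If $\E$ is trivial, take a modification as in Lemma \ref{lem: local}(3) with respect to a global section. It is induced from a $\mathbb{G}_a$-torsor on $\mathbb{P}^1$, so it is trivial.

Otherwise, choose a root $\alpha$ with $m=\langle\lambda,\alpha\rangle\ge2$. Modifying by $\alpha^\vee(\pi)^{\pm1}$ inside the torus replaces $\lambda$ by $\lambda-\alpha^\vee$. This point lies on the segment from $\lambda$ to $s_\alpha\lambda$. The sum of the terms of $\phi$ with $\beta\ne\pm\alpha$ is convex and $s_\alpha$-invariant, so it does not increase. The sum of the other two terms drops from $m-1$ to $\max(0,m-3)$.
\end{proof}
\end{lemma}

\begin{lemma}\label{lem: constant chain}
If $\xi\in H^1(F,G)$ is trivial over $K$, then $\xi_C$ is joined to the trivial torsor by a chain of elementary modifications in which all torsors are constant.
\begin{proof}
Let $\E_0,\dots,\E_n$ be the chain of Lemma \ref{lem: approx}, with $\E_0$ trivial and $\E_n=\xi_C$. Outside $P$ they are all identified with the trivial torsor. Let $s=\max_ih(\E_i)$, and choose distinct points $P_1,\dots,P_s\ne P$ of degree $2$. Given elements $\delta(g_l,a_l)\in D_{P_l}$, let $\E_i^{(m)}$ be the modification of $\E_i$ by these elements at $P_1,\dots,P_m$.

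The parameters $(g_l,a_l)$ are the $F$-points of the geometrically irreducible, unirational variety
\[ \prod_{l=1}^sR_{F(P_l)/F}(G\times\mathbb{A}^1). \]
Its $\bar F$-points describe independent modifications at the $2s$ geometric points. For fixed $i$ and $m$, the condition
\[ h(\E_i^{(m)})\le\max(0,h(\E_i)-m) \]
is open by semicontinuity. It holds at some $\bar F$-point by Lemma \ref{lem: local}(2) and repeated use of Lemma \ref{lem: h}(2). So some $F$-point satisfies all these conditions at once. For that choice, all torsors in
\[ \E_0,\ \E_0^{(1)},\ \dots,\ \E_0^{(s)},\ \E_1^{(s)},\ \dots,\ \E_n^{(s)},\ \E_n^{(s-1)},\ \dots,\ \E_n \]
are constant by Lemma \ref{lem: h}(1). Consecutive ones differ by an elementary modification.
\end{proof}
\end{lemma}

\begin{definition}
Let $\xi,\xi'\in H^1(F,G)$. We call $\xi'$ an \textit{elementary twist} of $\xi$ if there are a fundamental subgroup $S\subset G_\xi$ and a class $\eta\in H^1(F,S)$, trivial over $K$, whose image in $H^1(F,G_\xi)$ is $\xi'$.
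\end{definition}

\begin{lemma}\label{lem: one step}
If $\xi'_C$ is an elementary modification of $\xi_C$, then $\xi'=\xi$ or $\xi'$ is an elementary twist of $\xi$.
\begin{proof}
Let $v$ be the point of the modification and put $L=F(v)$. The torsor $\xi$ has an $L$-point, which identifies $G_\xi$ with $G$ over $L$. After twisting by $\xi$, the torsor $\E=\xi'_C$ is the modification of the trivial $G_\xi$-torsor by some $\delta(g,a)$. Put $x=gx^-$. Let $\bar x$ be its conjugate under $\Gal(L/F)$, for the $F$-structure of $G_\xi$. There are three cases.

Suppose that $x$ and $\bar x$ are opposite. They generate the Lie algebra of a fundamental subgroup $S\subset G_\xi$, which is defined over $F$. By Lemmas \ref{lem: split}(1) and \ref{lem: local}(2), we may assume that $gx^+=\bar x$. Then $\delta(g,a)g^{-1}\in S(K_v)$. So $\E$ is induced from an $S$-torsor $\mathcal{S}$ that is trivial outside $v$. The bundle $\ad\mathcal{S}$ is a direct summand of $\ad\E$, so $h(\mathcal{S})=0$. By Lemma \ref{lem: h}(1), $\mathcal{S}=\eta_C$ for some $\eta\in H^1(F,S)$. Thus $\xi'$ is an elementary twist of $\xi$.

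Suppose that they are not opposite and that $a\ne0$. Then they generate the Lie algebra of a unipotent $F$-subgroup. By Lemma \ref{lem: local}(3), $\E$ is induced from this subgroup. Since $H^1(C,\mathcal{O}_C)=0$, the torsor $\E$ is trivial, and $\xi'=\xi$.

Finally, suppose that they are not opposite and that $a=0$. Over $\bar F$, write $x=\g_\alpha$ and $\bar x=\g_\beta$ for a common maximal torus. By Lemma \ref{lem: local}(2), the modifications at the two points above $v$ are given by $\alpha^\vee(\pi)^{-1}$ and $\beta^\vee(\pi)^{-1}$. So $\E_{\bar F}$ is induced by the cocharacter $\pm(\alpha^\vee+\beta^\vee)\neq0$. Then $h(\E)>0$, which is impossible because $\E$ is constant.
\end{proof}
\end{lemma}

\begin{proposition}\label{prop: chain}
Under Assumption \ref{ass: conic}, every class in $H^1(F,G)$ that is trivial over $F(C)$ is obtained from the trivial class by finitely many elementary twists.
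\begin{proof}
Combine Lemmas \ref{lem: constant chain} and \ref{lem: one step}.
\end{proof}
\end{proposition}

\section{The Rost invariant}\label{sec: rost}

The fundamental subgroup in Proposition \ref{prop: chain} changes at every step. We now find conditions under which all the twists can be moved into the fixed subgroup $S_1$, where the Rost invariant detects them.

\subsection{Known properties and spin groups}

For a simply connected absolutely simple group $H$, let $r:H^1(F,H)\to H^3(F,\mathbb{Q}/\Z(2))$ be the Rost invariant. We view $H^3(F,\Z/2)$ as a subgroup of the target. We use the following facts; see \cite[\S31]{KMRT} and \cite{GMS03} where no other source is given.
\begin{enumerate}
\item[(R1)] The invariant $r$ commutes with field extensions and with inclusions of Dynkin index $1$. All inclusions of simple groups below have index $1$.
\item[(R2)] Under the identification of $H^1(F,H_\xi)$ with $H^1(F,H)$, the Rost invariant of $H_\xi$ is $r-r(\xi)$ \cite{Gil00}.
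\item[(R3)] For $S=\SL_1(Q)$, every class has the form $(c)_{z_S}$. Its Rost invariant is $(c)\cup[Q]$, and $r$ is injective.
\item[(R4)] For $\zeta\in H^1(F,\Spin(q))$, we have $q_\zeta-q\in I^3F$ and $r(\zeta)=e_3(q_\zeta-q)$.
\item[(R5)] In type $E_7$ we have $12r=0$. For the split group of type $E_7$, the kernel of $r$ is trivial over every field \cite{Gar01,Che03}.
\end{enumerate}

We also use standard results on quadratic forms \cite{Lam05}. The maps $e_n$ identify $I^nF/I^{n+1}F$ with $H^n(F,\Z/2)$ \cite{OVV07}, and forms in $I^nF$ of dimension less than $2^n$ are hyperbolic. Hence $I^{n+1}F=0$ if $\cd_2(F)\le n$. Forms in $I^3F$ of dimension $8$ are similar to Pfister forms, and those of dimension $10$ are isotropic. If $C$ is the conic of $Q$, then by \cite{Ara75}
\begin{equation}\label{eq: arason}
\ker\bigl(H^3(F,\Z/2)\to H^3(F(C),\Z/2)\bigr)=F^\times\cup[Q].
\end{equation}

\begin{lemma}\label{lem: forms}
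Let $q$ be a quadratic form of dimension $12$.
\begin{enumerate}
\item If $q\in I^3F$ and $e_3(q)=e_3(\rho)$ for a $3$-fold Pfister form $\rho$, then $q$ is similar to $\rho\perp2\Hy$.
\item The spinor norm of $q$ is surjective if $q$ is isotropic. It is also surjective if $\cd_2(F)\le4$ and $q$ has a subform similar to a $3$-fold Pfister form.
\item Two classes in $H^1(F,\Spin(q))$ are equal if their twisted forms are isometric and have surjective spinor norm.
\end{enumerate}
\begin{proof}
(1) If $\rho$ is hyperbolic, then $q\in I^4F$ is hyperbolic. Otherwise $q$ is not hyperbolic, but becomes so over $F(\rho)$. Its anisotropic part is then a multiple of $\rho$, necessarily of dimension $8$.

(2) The first claim is clear. For the second, $q$ contains a $9$-dimensional neighbor $\psi$ of a $4$-fold Pfister form, and we may assume that $\psi$ is anisotropic. For $c\in F^\times$, the form $\psi\perp-c\psi$ is a neighbor of a $5$-fold Pfister form, so it is isotropic. Hence $c$ is a quotient of two values of $q$.

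(3) The two classes have the same image in $H^1(F,\SO(q))$. The fiber over this image is the cokernel of the spinor norm of the twisted form.
\end{proof}
\end{lemma}

The next lemma is a version for torsors of Berhuy's classification of quaternionic skew-hermitian forms \cite{Ber07}, and we follow his method.

\begin{lemma}\label{lem: D6}
Let $H=\Spin(\A,\sigma)$ be the group $S^\perp$ for a fundamental subgroup $S$. Suppose that $\A$ has index at most $2$, that $H$ contains a split fundamental subgroup, and that $\cd_2(F)\le3$. Then $r$ has trivial kernel on $H^1(F,H)$.
\begin{proof}
Let $r(\zeta)=0$. We first show that $\zeta$ is trivial in $H^1(F,\SO(\A,\sigma))$. If $\A$ is split, this follows from (R4) and $I^4F=0$.

Otherwise $\sigma$ is adjoint to a skew-hermitian form $b$ over a quaternion division algebra. Let $C'$ be the conic of this algebra. Over $F(C')$, Morita equivalence turns $b_\zeta\perp-b$ into a quadratic form $f$, and $f\in I^4F(C')$ by (R4). At a closed point $v$, the algebra is already split over $F(v)$. So over the completion, $f$ is similar to a form defined over $F(v)$. Thus $e_4(f)$ is unramified.

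For a conic, every unramified class in $H^4(F(C'),\mathbb{Q}_2/\Z_2(3))$ comes from $F$ \cite[Proposition A.1]{KRS98}, and is therefore zero here. This group contains $H^4(F(C'),\Z/2)$, so $f\in I^5F(C')=0$. A skew-hermitian form that is hyperbolic over $F(C')$ is hyperbolic \cite{Dej01,PSS01}. Hence $b_\zeta\cong b$.

The kernel of $H^1(F,\SO(\A,\sigma))\to H^1(F,\mathrm{O}(\A,\sigma))$ has one nontrivial element. Twisting by it interchanges the Tits algebras of the two half-spin representations, which differ by $[\A]\neq0$. Twisting by $\zeta$ changes no Tits algebra. So $\zeta$ is trivial in $H^1(F,\SO(\A,\sigma))$ in this case too.

It follows that $\zeta$ comes from $\{1,z_W\}$. This group lies in the product of a split fundamental subgroup and its partner. So $\zeta$ comes from the partner, and it is trivial by (R1) and (R3).
\end{proof}
\end{lemma}

\subsection{Moving twists into one fundamental subgroup}

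\begin{assumption}\label{ass: three}
In this subsection $G$ has commuting fundamental subgroups $S_0$ and $S_1$, where $S_0$ is split and $S_1\cong\SL_1(Q)$ for a division algebra $Q$ with conic $C$. Moreover, one of the following holds.
\begin{enumerate}
\item[(a)] $t(G)=0$, so that $S_0^\perp=\Spin(q_0)$ with $q_0\in I^3F$, and $e_3(q_0)\in F^\times\cup[Q]$.
\item[(b)] $t(G)=[Q]$, the group $S_0^\perp$ has a split fundamental subgroup, and $\cd_2(F)\le4$.
\item[(c)] $\cd_2(F)\le3$.
\end{enumerate}
\end{assumption}

\begin{lemma}\label{lem: central}
Let $S$ be a fundamental subgroup with $Q(S)=t(G)$, so that $S^\perp=\Spin(q)$. If the spinor norm of $q$ is surjective, then $H^1(F,S)$ and $H^1(F,Z)$ have the same image in $H^1(F,G)$.
\begin{proof}
The class $(c)_{z_W}$ is trivial in $H^1(F,S^\perp)$, hence in $H^1(F,G)$. Let $(c)\in H^1(F,Z)$ act on it. By (\ref{eq: center}) we get $(c)_{z_S}=(c)_{z_G}$. Now apply (R3).
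\end{proof}
\end{lemma}

\begin{lemma}\label{lem: stable}
Each case of Assumption \ref{ass: three} is preserved when $G$ is twisted by a class that comes from $S_1$.
\begin{proof}
By (R3) we can use a cocycle with values in the center of $S_1$. It leaves $S_0$, $S_1$ and $t(G)$ unchanged. This settles (c), and also (a) by (R4). In case (b), the group $S_1^\perp$ contains $S_0$, so its quadratic form is isotropic. By Lemma \ref{lem: central} the class comes from $Z$, and the twisted group is isomorphic to $G$. All split fundamental subgroups are conjugate, so (b) still holds.
\end{proof}
\end{lemma}

\begin{lemma}\label{lem: absorb}
Let $S$ be any fundamental subgroup and let $\eta\in H^1(F,S)$ be trivial over $F(C)$. Then the image of $\eta$ in $H^1(F,G)$ comes from $S_1$.
\begin{proof}
By (\ref{eq: arason}), $r(\eta)=(c)\cup[Q]$ for some $c\in F^\times$. Put $\eta_1=(c)_{z_{S_1}}$, so that $r(\eta_1)=r(\eta)$. Choose $Y\supset S$ as in Lemma \ref{lem: Y}. Conjugating the pair $(S_0,S_1)$ by an element of $G(F)$ does not change the image of $H^1(F,S_1)$. So we may assume that $S_0\subset Y$.

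\textbf{Case (a).} By Lemma \ref{lem: forms}(1), $q_0$ contains $2\Hy$, so $S_0^\perp$ has a split fundamental subgroup. By Lemma \ref{lem: star}(1), $Y$ commutes with a split fundamental subgroup. This subgroup survives in $G_\eta$. By Lemma \ref{lem: split}(2), $\eta$ has the same image in $H^1(F,G)$ as some $\zeta\in H^1(F,S_0^\perp)$.

We show that $\zeta$ and $\eta_1$ have the same image. Twist by $\eta_1$. By (R2) and Lemma \ref{lem: stable}, it suffices to show that $\zeta$ dies in $H^1(F,G)$ when $r(\zeta)=0$. In that case $(q_0)_\zeta\cong\mu q_0$ for some $\mu\in F^\times$, by Lemma \ref{lem: forms}(1). The class $(\mu)_{z_{S_0}}\in H^1(F,S_0^\perp)$ has the same twisted form, and this form is isotropic. So $\zeta=(\mu)_{z_{S_0}}$ by Lemma \ref{lem: forms}(3). This class dies in $H^1(F,G)$ because $H^1(F,S_0)=1$.

\textbf{Case (b).} By Lemma \ref{lem: star}(1), $Y$ commutes with a fundamental subgroup $S^*$ with $Q(S^*)=[Q]$. By Construction \ref{con: perp}, $(S^*)^\perp=\Spin(q)$ for a form $q\in I^2F$ of dimension $12$ with Clifford invariant $[Q]$. The group $Y$ acts on the underlying space as $\mathbf{3}\oplus\mathbf{3}^*$ plus a trivial representation. So $q=q_Y\perp q'$, where $q_Y$ has dimension $6$ and $Y$ fixes $q'$. Since $S_0\subset Y$, we have $q_Y\cong2\Hy\perp\beta$ for a binary form $\beta$. Let $\lambda$ be a nonzero value of $\beta$.

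By (R4), the $8$-dimensional form $(q_Y)_\eta\perp-\beta$ lies in $I^3F$ and has invariant $(c)\cup[Q]$. It represents $-\lambda$, so it is isometric to $-\lambda\langle1,-c\rangle\otimes n_Q$. Hence
\[ q_\eta=q-\lambda n_Q+\lambda c\,n_Q \]
in the Witt ring. The form $q\perp-\lambda n_Q$ lies in $I^3F$, has dimension $16$ and contains $3\Hy$. So it is Witt equivalent to a form $\varphi$ similar to a $3$-fold Pfister form. Comparing dimensions gives
\[ q\cong\varphi\perp\lambda n_Q,\qquad q_\eta\cong\varphi\perp\lambda c\,n_Q. \]

Let $S_2\cong\SL_1(Q)$ be one of the two factors of $\Spin(\lambda n_Q)$. The class $(c)_{z_{S_2}}$ also twists $q$ into $\varphi\perp\lambda c\,n_Q$. By Lemma \ref{lem: forms}(2) and (3), it equals $\eta$ in $H^1(F,\Spin(q))$. So the image of $\eta$ comes from $S_2$.

It remains to compare $S_2$ with $S_1$. We have $S_2^\perp=\Spin(q_2)$, and this group contains $\Spin(\varphi)$ with Dynkin index $1$. So $\Spin(\varphi)$ is the spin group of an $8$-dimensional subform of $q_2$. It is of inner type with trivial Tits algebras, so this subform is similar to a Pfister form. By Lemmas \ref{lem: forms}(2) and \ref{lem: central}, the image of $\eta$ comes from $Z$. Lemma \ref{lem: central} also applies to $S_1$, because $S_1^\perp$ is isotropic. Thus the image of $\eta$ comes from $S_1$.

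\textbf{Case (c).} Apply Lemma \ref{lem: star}(2) to the support $W_1$ of $S_1$, and replace $S_1$ by $gS_1g^{-1}$. Then $H=(S^*)^\perp$ contains both $Y$ and $S_1$. By (\ref{eq: tits}), its algebra has index at most $2$. The twisted group $H_{\eta_1}$ has the same algebra and still contains $S_0$, so Lemma \ref{lem: D6} applies to it. Since $r(\eta)=r(\eta_1)$, it follows from (R2) that $\eta=\eta_1$ in $H^1(F,H)$.
\end{proof}
\end{lemma}

\begin{proposition}\label{prop: descent}
Under Assumption \ref{ass: three}, every $\xi\in H^1(F,G)$ that is trivial over $F(C)$ comes from $S_1$. If moreover $r(\xi)=0$, then $\xi$ is trivial.
\begin{proof}
Let $1=\xi_0,\dots,\xi_n=\xi$ be a chain of elementary twists, as in Proposition \ref{prop: chain}. Suppose that $\xi_i$ comes from $S_1$. By Lemma \ref{lem: stable}, we can apply Lemma \ref{lem: absorb} to $G_{\xi_i}$. It shows that $\xi_{i+1}$ comes from $S_1$ as well. The first claim follows by induction, and the second follows from (R1) and (R3).
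\end{proof}
\end{proposition}

\subsection{Main theorem for isotropic groups}

We apply Proposition \ref{prop: descent} once for each of its three cases.

\begin{theorem}\label{thm: rost}
The Rost invariant has trivial kernel on $H^1(F,G)$ in each of the following cases.
\begin{enumerate}
\item $G$ has two commuting split fundamental subgroups and $t(G)=0$.
\item $G$ has two commuting split fundamental subgroups and $\cd_2(F)\le4$.
\item $G$ has a split fundamental subgroup and $\cd_2(F)\le3$.
\end{enumerate}
\begin{proof}
Let $r(\xi)=0$. Denote the given split fundamental subgroups by $S_0$ and, in the first two cases, $S_0'$.

(1) We have $S_0^\perp=\Spin(q_0)$, where $q_0\in I^3F$ contains $2\Hy$. After scaling, $q_0=\rho\perp2\Hy$ for a $3$-fold Pfister form $\rho$. If $\rho$ is hyperbolic, then $G$ is split and (R5) applies. Otherwise write $\rho=\langle1,-c\rangle\otimes n_Q$, and let $S_1$ be a factor of $\Spin(n_Q)$. Over $F(C)$ the group $G$ is split, so $\xi$ is trivial there by (R5). Now use Proposition \ref{prop: descent} in case (a).

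(2) By (1) we may assume that $t(G)\ne0$. Let $S_1\cong\SL_1(Q)$ be the partner of $S_0'$ in $S_0^\perp$. By (\ref{eq: partner}), $[Q]=t(G)$. This class vanishes over $F(C)$, so $\xi$ is trivial there by (1). Now use Proposition \ref{prop: descent} in case (b).

(3) The algebra of $S_0^\perp$ has degree $12$ and index dividing $4$. So $W$ has a nondegenerate rational subspace of dimension $4$. Lemma \ref{lem: Y} with $S=S_0$ and Lemma \ref{lem: star}(2) then give a fundamental subgroup $S_1\cong\SL_1(Q)$ commuting with $S_0$. If $Q$ is split, (2) applies. Otherwise $S_1$ splits over $F(C)$ and $\cd_2(F(C))\le4$, so $\xi$ is trivial over $F(C)$ by (2). Now use Proposition \ref{prop: descent} in case (c).
\end{proof}
\end{theorem}

\begin{remark}
Part (1) concerns groups with trivial Tits algebra whose Rost invariant is a symbol. These are treated in \cite{GPS16}, and we claim no novelty for that part.
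\end{remark}

\section{Fields of cohomological dimension two}\label{sec: two}

\subsection{Existence of fundamental subgroups}

We first prove the conjecture for groups that have a fundamental subgroup, and then show that every group has one.

\begin{assumption}
In this subsection the base field $k$ has characteristic $0$ and satisfies $\cd_2(k)\le2$ and $\cd_3(k)\le2$. Its finite extensions have the same properties.
\end{assumption}

\begin{proposition}\label{prop: with fund}
If $G$ has a fundamental subgroup, then $H^1(k,G)=1$.
\begin{proof}
Let $\SL_1(Q)$ be the fundamental subgroup and let $\xi\in H^1(k,G)$. The $2$-primary and $3$-primary parts of $H^3(k,\mathbb{Q}/\Z(2))$ vanish, so $r(\xi)=0$ by (R5). If $Q$ is split, Theorem \ref{thm: rost}(3) applies directly.

Otherwise it applies over $k(C)$, since $\cd_2(k(C))\le3$. So $\xi$ is trivial over $k(C)$. By Proposition \ref{prop: chain}, $\xi$ is obtained from the trivial class by elementary twists. By (R3), $H^1(k,\SL_1(Q'))=1$ for every quaternion algebra $Q'$ over $k$. Hence none of these twists changes the class.
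\end{proof}
\end{proposition}

The next statement is due to Gille \cite{Gil01}. We include a proof for completeness.

\begin{lemma}\label{lem: index four}
If $t(G)$ has index at most $4$, then $G$ has a split fundamental subgroup.
\begin{proof}
By Albert's theorem, $t(G)=(a_1,b_1)+(a_2,b_2)$. The reduced norm of $(a_2,b_2)$ is surjective, so $b_1$ is a norm from one of its quadratic \'etale subalgebras. We may therefore choose the slots so that $(a_2,b_1)=0$. Put
\begin{align*}
Q_1&=(a_1,b_1), & Q_2&=(a_1,b_2), & Q_3&=(a_1,b_1b_2),\\
Q_1'&=(a_2,b_2), & Q_2'&=(a_1a_2,b_1b_2), & Q_3'&=(a_1a_2,b_2),
\end{align*}
and $Q_0=0$. Then $Q_1+Q_2+Q_3=0$ and $Q_i+Q_i'=t(G)$ for $i=1,2,3$.

In the split group, take a split fundamental subgroup $S_0$ and the factors $S_i,S_i'$ of $\Spin_4^3\to S_0^\perp$. Let $N_0,N_i,N_i'$ be their standard representations. By (\ref{eq: branching}), for a suitable labeling, the Lie algebra is the sum of the seven copies of $\mathfrak{sl}_2$ and the modules
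\[ N_i\otimes N_i'\otimes N_l\otimes N_l',\qquad N_0\otimes N_1\otimes N_2\otimes N_3,\qquad N_0\otimes N_i\otimes N_l'\otimes N_m', \]
where $\{i,l,m\}=\{1,2,3\}$. Let $\Sigma$ be the image of the product of the seven groups in the adjoint group. The central characters of these modules generate the character group of the kernel of $\Sigma\to\PGL_2^7$. For each module, the corresponding sum of four quaternion classes is zero. So the class of $(Q_0,Q_i,Q_i')$ in $H^1(k,\PGL_2^7)$ lifts to $H^1(k,\Sigma)$.

Twisting the split group by this lift gives a group $G^0$ with a split fundamental subgroup and with $t(G^0)=Q_0+Q_1+Q_1'=t(G)$. Since the Tits classes agree, $G$ is a twist of $G^0$ by a class in $H^1(k,G^0)$. By Proposition \ref{prop: with fund}, $G\cong G^0$.
\end{proof}
\end{lemma}

For index $8$ we use the classical device of comparing a parabolic subgroup over a quadratic extension with its conjugate; see \cite[Chapter 6]{PR94}.

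\begin{lemma}\label{lem: index eight}
Every $G$ has a fundamental subgroup.
\begin{proof}
By Lemma \ref{lem: index four}, we may assume that $t(G)$ has index $8$. A division algebra of degree $8$ and exponent $2$ contains a triquadratic field extension \cite{Row78}. So there is a quadratic extension $L/k$ over which $t(G)$ has index $4$.

Let $X$ be the variety of extremal lines. By Lemmas \ref{lem: index four} and \ref{lem: split}, $X_L$ is rational, and hence so is $R_{L/k}(X_L)$. Being opposite is a nonempty open condition on $X\times X$. So some $x\in X(L)$ is opposite to its conjugate $\bar x$. These two lines generate the Lie algebra of a fundamental subgroup defined over $k$.
\end{proof}
\end{lemma}

\subsection{Main theorem}

\begin{theorem}\label{thm: main}
Let $k$ be a perfect field with $\cd_2(k)\le2$ and $\cd_3(k)\le2$. Then $H^1(k,G)=1$ for every simply connected $k$-group $G$ of type $E_7$. Two such groups are isomorphic if and only if their Tits algebras are Brauer equivalent.
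\begin{proof}
In characteristic $0$, the first claim follows from Lemma \ref{lem: index eight} and Proposition \ref{prop: with fund}. Positive characteristic is treated in Appendix \ref{ap: char p}. For the second claim, two groups with the same Tits class differ by a class in $H^1(k,G)$, by the exact sequence $H^1(k,G)\to H^1(k,G/Z)\to H^2(k,Z)$.
\end{proof}
\end{theorem}

\begin{remark}
In characteristic $0$, such a group is anisotropic exactly when $t(G)$ has index $8$. One direction is Lemma \ref{lem: index four}. For the other, an isotropic group of type $E_7$ has one of the nodes $1$, $6$, $7$ circled \cite{Tit66}. The top weight space in $V$ of the corresponding cocharacter has dimension $12$, $2$ or $1$, and the index divides this dimension.

The anisotropic case does occur. The index is $8$ over a suitable field \cite{Mer96}, and Merkurjev's tower construction \cite{Mer91} embeds that field in one of cohomological dimension $2$ without lowering the index.
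\end{remark}

\appendix

\section{Positive characteristic}\label{ap: char p}

We finish the proof of Theorem \ref{thm: main} by a standard lifting argument. Let $k$ be perfect of characteristic $p>0$, and let $\xi\in H^1(k,G)$. Let $R$ be the ring of Witt vectors of $k$, with fraction field $K_0$. By Hensel's lemma, $G$ lifts to a simply connected group scheme over $R$, and $\xi$ lifts to a torsor $\E$ under it.

The surjection $\Gal(\bar K_0/K_0)\to\Gal(\bar k/k)$ has a continuous homomorphic section; see \cite[II.4.3]{Ser97} and \cite{KPR86}. Let $K$ be the fixed field of its image. Then $K$ has characteristic $0$ and the same absolute Galois group as $k$. By the case already proved, $\E$ has a $K$-point.

This point is defined over a finite extension $K_1\subset K$ of $K_0$. The absolute Galois group of $K_1$ maps onto that of $k$, so $K_1$ has residue field $k$. By the theorem of Nisnevich, $\E$ has a point over the valuation ring of $K_1$. Its reduction shows that $\xi$ is trivial.

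\begin{thebibliography}{99}

\bibitem{Ara75} J. K. Arason, Cohomologische Invarianten quadratischer Formen, \emph{J. Algebra} 36 (1975), 448--491.

\bibitem{BP95} E. Bayer-Fluckiger and R. Parimala, Galois cohomology of the classical groups over fields of cohomological dimension $\le2$, \emph{Invent. Math.} 122 (1995), 195--229.

\bibitem{Ber07} G. Berhuy, Cohomological invariants of quaternionic skew-hermitian forms, \emph{Arch. Math.} 88 (2007), 434--447.

\bibitem{BoT65} A. Borel and J. Tits, Groupes r\'eductifs, \emph{Publ. Math. IH\'ES} 27 (1965), 55--150.

\bibitem{BoT73} A. Borel and J. Tits, Homomorphismes ``abstraits'' de groupes alg\'ebriques simples, \emph{Ann. of Math.} 97 (1973), 499--571.

\bibitem{BrT72} F. Bruhat and J. Tits, Groupes r\'eductifs sur un corps local I, II, \emph{Publ. Math. IH\'ES} 41 (1972), 5--251, and 60 (1984), 5--184.

\bibitem{Ces26} K. \v{C}esnavi\v{c}ius, Kneser--Tits over fields of cohomological dimension $\le2$, with an appendix by A. Bouthier and F. Scavia, arXiv:2611.27803.

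\bibitem{Che03} V. Chernousov, The kernel of the Rost invariant, Serre's conjecture II and the Hasse principle for quasi-split groups ${}^{3,6}D_4$, $E_6$, $E_7$, \emph{Math. Ann.} 326 (2003), 297--330.

\bibitem{CSUW01} A. M. Cohen, A. Steinbach, R. Ushirobira and D. Wales, Lie algebras generated by extremal elements, \emph{J. Algebra} 236 (2001), 122--154.

\bibitem{Dej01} I. Dejaiffe, Formes antihermitiennes devenant hyperboliques sur un corps de d\'eploiement, \emph{C. R. Acad. Sci. Paris S\'er. I} 332 (2001), 105--108.

\bibitem{Gar01} S. Garibaldi, The Rost invariant has trivial kernel for quasi-split groups of low rank, \emph{Comment. Math. Helv.} 76 (2001), 684--711.

\bibitem{GMS03} S. Garibaldi, A. Merkurjev and J.-P. Serre, \emph{Cohomological invariants in Galois cohomology}, Amer. Math. Soc., 2003.

\bibitem{GPS16} S. Garibaldi, V. Petrov and N. Semenov, Shells of twisted flag varieties and the Rost invariant, \emph{Duke Math. J.} 165 (2016), 285--339.

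\bibitem{GQ09} S. Garibaldi and A. Qu\'eguiner-Mathieu, Pfister's theorem for orthogonal involutions of degree $12$, \emph{Proc. Amer. Math. Soc.} 137 (2009), 1215--1222.

\bibitem{GHZ26} N. Geldhauser, A. Henke and M. Zhykhovich, Motives, cohomological invariants and the Freudenthal magic square, arXiv:2603.10617.

\bibitem{Gil00} P. Gille, Invariants cohomologiques de Rost en caract\'eristique positive, \emph{K-Theory} 21 (2000), 57--100.

\bibitem{Gil01} P. Gille, Cohomologie galoisienne des groupes quasi-d\'eploy\'es sur des corps de dimension cohomologique $\le2$, \emph{Compositio Math.} 125 (2001), 283--325.

\bibitem{Gil19} P. Gille, \emph{Groupes alg\'ebriques semi-simples en dimension cohomologique $\le2$}, Lecture Notes in Math. 2238, Springer, 2019.

\bibitem{Gro57} A. Grothendieck, Sur la classification des fibr\'es holomorphes sur la sph\`ere de Riemann, \emph{Amer. J. Math.} 79 (1957), 121--138.

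\bibitem{Guo22} N. Guo, The Grothendieck--Serre conjecture over semilocal Dedekind rings, \emph{Transform. Groups} 27 (2022), 897--917.

\bibitem{Har67} G. Harder, Halbeinfache Gruppenschemata \"uber Dedekindringen, \emph{Invent. Math.} 4 (1967), 165--191.

\bibitem{KRS98} B. Kahn, M. Rost and R. Sujatha, Unramified cohomology of quadrics I, \emph{Amer. J. Math.} 120 (1998), 841--891.

\bibitem{KMRT} M.-A. Knus, A. Merkurjev, M. Rost and J.-P. Tignol, \emph{The book of involutions}, Amer. Math. Soc., 1998.

\bibitem{KPR86} F.-V. Kuhlmann, M. Pank and P. Roquette, Immediate and purely wild extensions of valued fields, \emph{Manuscripta Math.} 55 (1986), 39--67.

\bibitem{Lam05} T. Y. Lam, \emph{Introduction to quadratic forms over fields}, Amer. Math. Soc., 2005.

\bibitem{Mer91} A. Merkurjev, Simple algebras and quadratic forms, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 55 (1991), 218--224.

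\bibitem{Mer96} A. Merkurjev, Maximal indexes of Tits algebras, \emph{Doc. Math.} 1 (1996), 229--243.

\bibitem{Nis84} Y. Nisnevich, Espaces homog\`enes principaux rationnellement triviaux et arithm\'etique des sch\'emas en groupes r\'eductifs sur les anneaux de Dedekind, \emph{C. R. Acad. Sci. Paris S\'er. I} 299 (1984), 5--8.

\bibitem{OVV07} D. Orlov, A. Vishik and V. Voevodsky, An exact sequence for $K^M_*/2$ with applications to quadratic forms, \emph{Ann. of Math.} 165 (2007), 1--13.

\bibitem{PSS01} R. Parimala, R. Sridharan and V. Suresh, Hermitian analogue of a theorem of Springer, \emph{J. Algebra} 243 (2001), 780--789.

\bibitem{PR94} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{QT15} A. Qu\'eguiner-Mathieu and J.-P. Tignol, The Arason invariant of orthogonal involutions of degree $12$ algebras, \emph{Doc. Math.}, Extra Volume Merkurjev (2015), 529--576.

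\bibitem{Ros90} M. Rost, On quadratic forms isotropic over the function field of a conic, \emph{Math. Ann.} 288 (1990), 511--513.

\bibitem{Row78} L. H. Rowen, Central simple algebras, \emph{Israel J. Math.} 29 (1978), 285--301.

\bibitem{Ser62} J.-P. Serre, Cohomologie galoisienne des groupes alg\'ebriques lin\'eaires, \emph{Colloque sur la th\'eorie des groupes alg\'ebriques}, Bruxelles, 1962, 53--68.

\bibitem{Ser97} J.-P. Serre, \emph{Galois cohomology}, Springer, 1997.

\bibitem{Sme25} M. Smet, Cubic norm pairs and hermitian cubic norm structures, arXiv preprint, January 2025.

\bibitem{Sus85} A. Suslin, Algebraic $K$-theory and the norm residue homomorphism, \emph{J. Soviet Math.} 30 (1985), 2556--2611.

\bibitem{Tit66} J. Tits, Classification of algebraic semisimple groups, \emph{Proc. Sympos. Pure Math.} 9, Amer. Math. Soc., 1966, 33--62.

\end{thebibliography}

\end{document}
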